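\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hel}{\mathcal{H}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\chain}{\rightsquigarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
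\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Young measures and dense coadjoint orbits]{Young measures and the Arnold--Khesin conjecture on the density of coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arnold and Khesin conjectured that some coadjoint orbit of the volume-preserving diffeomorphism group of a closed three-manifold is somewhere dense in its level set of helicity, for a suitable topology. For the $C^1$ topology on vorticity this was recently disproved. We prove that the orbit of every field whose vorticity has finitely many zeros is dense in the whole level set, in the $C^\alpha$ and $H^s$ norms of the velocity, for all $\alpha,s<1$. The statement fails for $s=1$. In particular, smooth incompressible flows bring a generic frozen-in magnetic field arbitrarily close to a Woltjer--Taylor state in every negative Sobolev norm. The proof follows the Young measure of a passive vector field under rapidly oscillating flows with bounded stretching: each phase keeps its topology, while the barycentre reconnects.
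\end{abstract}
\maketitle

\section{Introduction}

This paper shows that a generic coadjoint orbit of three-dimensional ideal hydrodynamics is dense in its level set of helicity, in every H\"older or Sobolev norm which controls less than one derivative of the velocity. We work with bounded oscillations of a passive vector field, like those described through Young measures by Butori, Flandoli, Luongo and Tahraoui \cite{BFLT}. We begin with a flow box, where the whole mechanism is visible, and then pass to an arbitrary closed manifold.

\subsection{Coadjoint orbits and helicity}
On a closed three-manifold $M$, let $B=\curl u$ evolve by
\begin{equation}\label{induction}
\partial_tB+v\cdot\nabla B=B\cdot\nabla v,\qquad \dive v=0 .
\end{equation}
This equation governs both the vorticity of an ideal fluid and the magnetic field of a perfect conductor. The states which can be reached from $u$, as $v$ ranges over all smooth time-dependent fields, form the coadjoint orbit $\Orb(u)$. The helicity
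\[
\Hel(u)=\int_M u\cdot\curl u\ \vol
\]
is constant on it. The following conjecture comes from \cite[Section I.9]{AK}; we use the formulation of \cite[Conjecture 5]{CCT}.
\begin{quote}
\emph{There is a field whose coadjoint orbit is somewhere dense in its level set of helicity, for some topology.}
\end{quote}
The topologies of interest are those in which helicity is continuous. On the Sobolev scale this means $u\in H^s$ with $s\geq 1/2$.

In favour of the conjecture, it is known that differentiable invariants with a sufficiently regular derivative are functions of helicity \cite{EPT,Ku,KPY}. These results do not describe the closure of any orbit. What is known about closures points the other way. The helicities of invariant subdomains \cite{Mof} and the asymptotic crossing number \cite{FH} bound $\norm{B}_{L^2}$ from below on an orbit, and KAM theory gives obstructions in $C^k$ for $k>4$ \cite{KKP}. Recently Cardona, Chaidez and Torres de Lizaur \cite{CCT} disproved the conjecture for the $C^1$ topology on $B$. We are not aware of an earlier positive result in a topology for which helicity is continuous.

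We prove that, if $\curl u$ has finitely many zeros, the closure of its orbit among smooth divergence-free fields is
\[
\overline{\Orb(u)}^{\,H^s}=
\begin{cases}
\text{the whole space}, & 0\leq s<1/2,\\
\{u':\ \Hel(u')=\Hel(u)\}, & 1/2\leq s<1.
\end{cases}
\]
So the conjecture is true, with an open and dense set of fields in place of one field, and with everywhere dense in place of somewhere dense.

For a magnetic field the result has the following meaning. The relaxation theory of Woltjer and Taylor \cite{Wo,Tay} keeps helicity and discards all the other constraints imposed by \eqref{induction}. That helicity survives in the ideal limit was proved in \cite{FL}. Our theorem says that, once small-scale oscillations are averaged out, the other constraints do not restrict the fields which can be reached, even if the resistivity is zero and the flow is smooth. Flexibility was known for rough solutions. In \cite{FLS} ideal MHD is relaxed to the condition $E\cdot B=0$ on the electric field, and in \cite{DFLM} arbitrary evolutions are approximated by weak solutions of the resistive equation with non-Lipschitz velocity. Those solutions are not obtained by transport along diffeomorphisms. The scheme of \cite{GS} does work with volume-preserving diffeomorphisms, but it keeps the induction equation exact and relaxes only the momentum equation.

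\subsection{Oscillating passive vector fields}
In \cite{BFLT}, equation \eqref{induction} is driven by a random velocity of wavelength $1/n$, scaled so that the stretching remains of order one. The solutions are then bounded but converge only weakly. The key idea of that work is to follow their Young measure $\nu(t,p,db)$, through a Vlasov equation in the position $p$ and in the value $b$ of the field. The weak limit is only the barycentre of $\nu$. In their scaling the velocity is small, and the barycentre does not move.

We use laminates, in a deterministic setting where the stretching is still of order one, but the velocity is of order one too. In coordinates $p=(x,y,z)$ suppose that $B=\nabla X\times\nabla y$, and take
\[
v^n(t,p)=v(t,p,ny),
\]
where $v(t,p,\theta)$ is divergence-free, periodic in $\theta$ and tangent to the planes $y=\mathrm{const}$. Since $B$ is tangent to the same planes, no factor $n$ appears in $B\cdot\nabla v^n$. The solution is $B(t,p,ny)$, where $B(\cdot,\cdot,\theta)$ is the field advected by $v(\cdot,\cdot,\theta)$. Its Young measure is the average in $\theta$ of the measures $\nu_\theta=\delta_{B(t,p,\theta)}$, which solve
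\[
\partial_t\nu_\theta+\dive_p(v\,\nu_\theta)+\dive_b\big((b\cdot\nabla v)\,\nu_\theta\big)=0 .
\]
Each phase $\theta$ is frozen in its own flow, but the barycentre need not be frozen in any flow. For instance, the shears $z\mapsto z+\sigma(x)\sin\theta$ turn $X=x-z^2$, on average, into
\[
x-z^2-\tfrac12\sigma(x)^2 .
\]
For a suitable bump $\sigma$ this function has closed level curves. A ring of flux has been detached from the rest of the field.

We use such a ring to carry away a braided piece of the field, rearrange it, and put it back. This changes the holonomy of a flow box by a commutator. Banyaga's simplicity theorem \cite{Ba} then gives every change with zero Calabi invariant, and the Calabi invariant is the helicity.

Several ingredients are borrowed. Laminates and their Young measures go back to Tartar \cite{Tar}. The relation between helicity and the Calabi invariant is due to Gambaudo and Ghys \cite{GG}, and the insertion of disc maps into flow boxes is used to study helicity in \cite{ES}. That antiparallel reconnection is compatible with conservation of helicity is discussed in \cite{LRS}. We also use Moser's method \cite{Mos} and Gromov's one-dimensional convex integration \cite{Gr}.

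\subsubsection*{Plan of the Paper}
Section \ref{sec:setup} fixes the setting and states Theorems \ref{thm:main} and \ref{thm:norms}. Section \ref{sec:box} treats a flow box, and Section \ref{sec:global} deduces the results on $M$. There are two appendices. Appendix \ref{app:corr} proves a convex integration lemma of a standard type, and Appendix \ref{app:energy} explains what fails in the energy norm of $B$.

\section{Geometric Setup and Main Results}\label{sec:setup}

\subsection{Notation}
Throughout, $M$ is a closed, connected, oriented Riemannian three-manifold with volume form $\vol$. All fields, forms and maps are smooth, and all charts and diffeomorphisms preserve orientation.

Let $\X$ be the space of divergence-free fields on $M$. For a $1$-form $A$, let $u_A$ be the unique element of $\X$ whose dual $1$-form differs from $A$ by an exact form. Then
\[
\iota_{\curl u_A}\vol=dA,\qquad \Hel(u_A)=\Hel(A):=\int_MA\wedge dA .
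\]
We set $\X_h=\{u\in\X:\Hel(u)=h\}$, and denote by $\F_h$ the set of $u\in\X_h$ such that $\curl u$ has finitely many zeros, possibly none. The coadjoint orbit of $u_A$ is
\[
\Orb(u_A)=\{u_{\varphi^*A}:\ \varphi\text{ isotopic to the identity},\ \varphi^*\vol=\vol\}.
\]
By \cite{Mos}, these $\varphi$ are exactly the time-one maps of time-dependent divergence-free fields.

\begin{definition}\label{def:conv}
A sequence $u_n\in\X$ converges boundedly to $u\in\X$ if $u_n\to u$ weakly in $L^2$ and $\sup_n\norm{\curl u_n}_{L^\infty}<\infty$. For $S\subset\X$, we denote by $\cl S$ the smallest subset of $\X$ which contains $S$ and is closed under bounded convergence.
\end{definition}

By elliptic estimates, a boundedly convergent sequence is bounded in $W^{1,q}$ for all $q<\infty$. It therefore converges in $C^\alpha$ and in $H^s$ for all $\alpha,s<1$, and $\Hel(u_n)\to\Hel(u)$. In terms of forms, $u_{A_n}\to u_A$ boundedly if and only if
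\begin{equation}\label{convforms}
\sup_n\norm{dA_n}_{L^\infty}<\infty\quad\text{and}\quad\int_M(A_n-A)\wedge\eta\to0\ \text{ for every closed $2$-form }\eta .
\end{equation}
Hence pullback by a fixed diffeomorphism, volume-preserving or not, commutes with $\cl$. It follows that the relation
\[
A\succ A'\quad\Longleftrightarrow\quad u_{A'}\in\cl\Orb(u_A)
\]
is transitive.

A \emph{box} is a product $Q=D\times I\subset\R^3$ of a bounded open rectangle and a bounded open interval. Its points are $p=(w,z)$ with $w=(x,y)$. The planes $z=\mathrm{const}$ are called horizontal, and
\[
\Omega=dx\wedge dy .
\]
A box in $M$ is an open set identified with a box by a chart. A \emph{deformation} of $Q$ is the endpoint of an isotopy which starts at the identity and is supported in a compact subset of $Q$.

For a function or form $f$ depending on $\theta\in\R/2\pi\Z$, we denote by $\av f$ its mean and by
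\[
f^\sharp(\theta)=\int_0^\theta\big(f(\theta')-\av f\big)\,d\theta'
\]
the periodic primitive of its oscillating part.

\subsection*{Some Preliminaries on Forms and Diffeomorphisms}
Near a point where $dA\neq0$ there are coordinates in which $dA=\Omega$. We call them flow box coordinates. A \emph{twist} for $A$ is a form $c=f\,dz$, with $f$ compactly supported in such a chart and $2\int f\,dx\,dy\,dz=1$. Since $c\wedge dc=0$, for every $1$-form $A'$ and every $\lambda\in\R$ we have
\begin{equation}\label{twist}
\Hel(A'+\lambda c)=\Hel(A')+2\lambda\int_Mc\wedge dA',\qquad 2\int_Mc\wedge dA=1 .
\end{equation}
Moreover $dA+\lambda\,dc=\Omega+\lambda\,df\wedge dz$ has no zeros in the chart. So a twist changes helicity by any amount without creating zeros.

\begin{lemma}\label{lem:div}
Let $K$ be a compact subset of a product of open intervals $I_1\times\dots\times I_d$. There is a compact subset $K'$ of this product such that every $f$ supported in $K$ with zero integral is the divergence of a field $V$ supported in $K'$, with $\norm V_{C^j}\leq C_K\norm f_{C^j}$ for $j=0,1$.
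\end{lemma}
\begin{proof}
Fix $\eta_i\in C_c^\infty(I_i)$ with integral one. Put $f_0=f$ and $f_i=\int f_{i-1}\,dx_i$, so that $f_d=0$. The field with components
\[
V_i=\eta_1(x_1)\cdots\eta_{i-1}(x_{i-1})\int_{-\infty}^{x_i}(f_{i-1}-\eta_if_i)\,dx_i
\]
has the required properties.
\end{proof}

For a rectangle $D$, let $\Ham_c(D)$ be the group of time-one maps of fields $Y_t$ with $\iota_{Y_t}\Omega=dG_t$ and $G\in C_c^\infty([0,1]\times D)$. We need two classical theorems.

\begin{theorem}[Smale \cite{Sm}]\label{thm:smale}
The group of compactly supported diffeomorphisms of $D$ is contractible. In particular, a smooth loop in this group based at the identity can be contracted smoothly through such loops, with supports in a fixed compact set.
\end{theorem}

\begin{theorem}[Banyaga \cite{Ba}]\label{thm:banyaga}
The Calabi invariant $\Cal(g)=\int_0^1\int_DG_t\,\Omega\,dt$ depends only on the time-one map $g$. It defines a homomorphism $\Ham_c(D)\to\R$ whose kernel is a simple group.
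\end{theorem}

\subsection{Main Results}

\begin{theorem}\label{thm:main}
For every $h\in\R$ and every $u\in\F_h$, we have $\cl\Orb(u)=\X_h$.
\end{theorem}

The consequences for norm topologies are as follows. The first two items prove the conjecture of Arnold and Khesin.

\begin{theorem}\label{thm:norms}
Let $h\in\R$.
\begin{enumerate}
\item The set $\F_h$ contains an open and dense subset of $\X_h$, for the $C^\infty$ topology.
\item Let $u\in\F_h$. The closure of $\Orb(u)$ in $\X$ is $\X_h$ for the norms $H^s$, $1/2\leq s<1$, and $C^\alpha$, $1/2<\alpha<1$. It is $\X$ for the norms $H^s$, $0\leq s<1/2$, and $C^\alpha$, $0<\alpha<1/2$.
\item There is $u\in\F_h$ whose orbit is not dense in $\X_h$ for the $H^1$ norm.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:taylor}
Let $u_0\in\F_h$, $u_1\in\X_h$ and $s,\eps>0$. There is a smooth divergence-free velocity $v$ on $[0,1]\times M$ such that the solution of \eqref{induction} with $B(0)=\curl u_0$ satisfies
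\[
\norm{B(1)-\curl u_1}_{H^{-s}}<\eps .
\]
\end{corollary}

One may take for $\curl u_1$ a Woltjer--Taylor state, that is, a minimizer of magnetic energy at helicity $h$. This is an eigenfield of $\curl$ if $h\neq0$, and is zero if $h=0$.

\begin{remark}
Some assumption on the zeros is necessary, because curl-free fields are fixed by the coadjoint action. We do not treat nonzero vorticities with infinitely many zeros. We also do not decide whether \emph{some} orbit is dense for a norm on $B$ between $L^2$ and $C^1$.
\end{remark}

\section{The Case of a Flow Box}\label{sec:box}

It is convenient to allow compressible maps at intermediate stages and to keep track of the mass separately. A \emph{state} on a box $Q$ is a pair $(\omega,\mu)$ of a closed $2$-form and a positive volume form.

\begin{definition}\label{def:chain}
We write $(\omega,\mu)\to(\omega',\mu')$ if there are deformations $\varphi_n$, all supported in one compact subset of $Q$, such that
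\[
\varphi_n^*\mu=\mu'\ \text{ for all }n,\qquad \varphi_n^*\omega-\omega\to\omega'-\omega\ \text{ weakly$^*$ in }L^\infty(Q).
\]
We write $(\omega,\mu)\chain(\omega',\mu')$ if the two states are joined by a finite chain of such steps. Finally, we write $\omega\rhd\omega'$ if for every $\mu$ there is $\mu'$ with $(\omega,\mu)\chain(\omega',\mu')$.
\end{definition}

The relations $\chain$ and $\rhd$ are transitive, and $\omega\rhd\varphi^*\omega$ for every deformation $\varphi$. They are preserved by diffeomorphisms between boxes and by multiplication of the $2$-forms by a constant. A chain in a box embedded in $Q$ is also a chain in $Q$. Along a chain, $\omega$ and $\mu$ change only on a compact set, and the change of $\mu$ has zero integral.

The aim of this section is the following result.

\begin{proposition}\label{prop:box}
Let $a$ be a compactly supported $1$-form on a box $Q$ such that
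\[
(\Omega+da)\wedge dz>0,\qquad\int_Q(2a\wedge\Omega+a\wedge da)=0 .
\]
Then $(\Omega,\mu)\chain(\Omega+da,\mu)$ for every volume form $\mu$.
\end{proposition}

The proof rests on the averaging lemma of Section \ref{sec:young}. We use it in Section \ref{sec:mass} to move mass across field lines, and in Section \ref{sec:reconnect} to reconnect them.

\subsection{The Barycentre of the Young Measure}\label{sec:young}

\begin{lemma}\label{lem:young}
Let $(\omega,\mu)$ be a state on $Q$, with $\omega=dX\wedge dy$ near a compact set $K\subset Q$ for some function $X$. Let $\psi_{\theta,t}$, for $\theta\in\R/2\pi\Z$ and $t\in[0,1]$, be a smooth family of diffeomorphisms supported in $K$, with
\[
\psi_{\theta,0}=\id,\qquad y\circ\psi_{\theta,t}=y .
\]
Then, with $\psi_\theta=\psi_{\theta,1}$,
\[
(\omega,\mu)\to\big(\av{\psi_\theta^*\omega},\av{\psi_\theta^*\mu}\big).
\]
\end{lemma}

\begin{proof}
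Call the two averages $\bar\omega$ and $\bar\mu$. For $f=f(p,\theta)$ write $f^{(n)}(p)=f(p,ny)$. Derivatives of $f$ are taken at fixed $\theta$.

\emph{Step 1: the oscillating field.} Set $\Psi_n(p)=\psi_{ny}(p)$. This map restricts to a diffeomorphism of each plane $y=\mathrm{const}$, and so does $p\mapsto\psi_{ny,t}(p)$. Hence $\Psi_n$ is a deformation supported in $K$. The function $e(p,\theta)=X(\psi_\theta(p))-X(p)$, extended by zero, is smooth and supported in $K$. Since $dy\wedge dy=0$,
\[
\Psi_n^*\omega=\omega+d(e^{(n)})\wedge dy=\omega+(de)^{(n)}\wedge dy .
\]
These forms are bounded on compact sets, uniformly in $n$. Moreover
\[
(e^{(n)}-\av e)\,dy=\tfrac1n\,d\big((e^\sharp)^{(n)}\big)-\tfrac1n(de^\sharp)^{(n)},
\]
and therefore
\begin{equation}\label{potential}
\Psi_n^*\omega=\bar\omega+da_n,\qquad a_n=-\tfrac1n(de^\sharp)^{(n)}=O(1/n).
\end{equation}

\emph{Step 2: correction of the volume.} Let $\rho(p,\theta)$ be the density of $\psi_\theta^*\mu$. Again because $dy\wedge dy=0$, the density of $\Psi_n^*\mu$ is $\rho^{(n)}$. The function $\rho^{(n)}-\av\rho$ is supported in $K$, has zero integral, and equals
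\[
\partial_y\big(\tfrac1n(\rho^\sharp)^{(n)}\big)-\tfrac1n(\partial_y\rho^\sharp)^{(n)} .
\]
So the last term has zero integral too. It is $O(1/n)$ in $C^0$ and $O(1)$ in $C^1$. By Lemma \ref{lem:div},
\[
\rho^{(n)}-\av\rho=\dive V_n,\qquad\norm{V_n}_{C^0}\leq C/n,\qquad\norm{V_n}_{C^1}\leq C,
\]
with $V_n$ supported in a fixed compact set.

Put $\rho_t=(1-t)\av\rho+t\rho^{(n)}$ and $v_t=-V_n/\rho_t$. On that compact set $\rho_t\geq1/C$ and $|\nabla\rho_t|\leq Cn$, whence
\begin{equation}\label{scaling}
\norm{v_t}_{C^0}\leq C/n,\qquad\norm{v_t}_{C^1}\leq C .
\end{equation}
Let $\chi_n$ be the time-one map of $v_t$. Since $\partial_t\rho_t+\dive(\rho_tv_t)=0$, we have $\chi_n^*\Psi_n^*\mu=\bar\mu$.

\emph{Step 3: the limit.} Take $\varphi_n=\Psi_n\circ\chi_n$. By \eqref{scaling}, $\chi_n\to\id$ uniformly and $D\chi_n$ is bounded. Thus $D\chi_n$ converges weakly$^*$ to the identity matrix, and $\varphi_n^*\omega-\omega$ is bounded. Write $\bar\omega=d\bar A$ on $Q$. Then $\chi_n^*\bar A\to\bar A$ and $\chi_n^*a_n\to0$ in distributions. By \eqref{potential},
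\[
\varphi_n^*\omega=d(\chi_n^*\bar A+\chi_n^*a_n)\to\bar\omega
\]
in distributions. Together with the bound, this is the required convergence.
\end{proof}

\begin{remark}
The forms $\Psi_n^*\omega$ generate the Young measure $\av{\delta_{\psi_\theta^*\omega(p)}}$, whose barycentre is $\bar\omega$. The scaling \eqref{scaling} is the deterministic counterpart of the one in \cite{BFLT}. As happens there, such a velocity may change the Young measure but leaves its barycentre in place.
\end{remark}

\subsection{Redistribution of Mass}\label{sec:mass}

\begin{lemma}\label{lem:mass}
If $\mu,\mu'$ are volume forms on $Q$ and $\mu'-\mu$ is compactly supported with zero integral, then $(\Omega,\mu)\chain(\Omega,\mu')$.
\end{lemma}

\begin{proof}
After shrinking $Q=D\times I$, we may assume that the densities $\rho,\rho'$ are smooth and positive on $\overline Q$. Let $m=\int_I\rho\,dz$ and $m'=\int_I\rho'\,dz$ be their marginals on $D$.

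\emph{Step 1: equal marginals.} If $m=m'$, define $Z(w,z)$ by
\[
\int_{\inf I}^{Z}\rho(w,z')\,dz'=\int_{\inf I}^z\rho'(w,z')\,dz' .
\]
The map $(w,z)\mapsto(w,Z)$ is compactly supported, and linear interpolation shows that it is a deformation. It preserves $\Omega$ and pulls $\mu$ back to $\mu'$. So, in general, it suffices to reach some volume form with marginal $m'$.

\emph{Step 2: a small change of the marginal.} Let $f\in C_c^\infty(D)$ and $m_0>0$. We claim that there is $N_0=N_0(f,m_0)$ such that, for $N\geq N_0$, any marginal $m>m_0$ can be changed into $m+\partial_xf/N$ while keeping $\Omega$.

Use $\int_{\inf I}^z\rho$ as the new vertical coordinate. This changes neither $\Omega$ nor the marginals, and $\mu$ becomes the Lebesgue form on a domain containing the box $D\times(0,m_0)$. Choose $\kappa\in C_c^\infty(D;[0,1])$ equal to one on $\supp f$, and a nonzero $b\in C_c^\infty(0,m_0)$ with $|b'|<1$. For $0<\eps<1/(1+\norm{\partial_xf}_{L^\infty})$ define
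\begin{align*}
\psi^1_\theta(x,y,z)&=\big(x,\,y,\,z+\kappa(w)b(z)\sin\theta\big),\\
\psi^2_\theta(x,y,z)&=\big(x+\eps f(w)b'(z)\sin\theta,\,y,\,z\big).
\end{align*}
Lemma \ref{lem:young} applies to $X=x$ and $\psi_\theta=\psi^1_\theta\circ\psi^2_\theta$; the isotopy is obtained by replacing $\sin\theta$ with $t\sin\theta$. Since $\av{x\circ\psi_\theta}=x$, the averaged $2$-form is $\Omega$. Since $\kappa\circ\psi^2_\theta=\kappa$, the averaged density is
\[
\av{(1+\kappa b'\sin\theta)(1+\eps\,\partial_xf\,b'\sin\theta)}=1+\tfrac\eps2(b')^2\,\partial_xf .
\]
The choice $\eps=2/(N\int(b')^2)$ proves the claim. The same argument works with $\partial_y$ in place of $\partial_x$.

\emph{Step 3: conclusion.} By Lemma \ref{lem:div}, $m'-m=\partial_xf_1+\partial_yf_2$ with $f_1,f_2\in C_c^\infty(D)$. Add $\partial_xf_1/N$ and $\partial_yf_2/N$ alternately, $N$ times each. For large $N$ all the intermediate marginals exceed $m_0=\frac12\min_{\overline D}\min(m,m')$, so Step 2 applies each time.
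\end{proof}

\subsection{Reconnection}\label{sec:reconnect}
Let $(g_z)_{z\in I}$ be a smooth path in $\Ham_c(D)$ with supports in a fixed compact set. Assume that it equals $\id$ near the lower end of $I$ and $g$ near the upper end. We call
\[
F^*\Omega,\qquad\text{where }F:Q\to D,\quad F(w,z)=g_z(w),
\]
a \emph{braid form} of $g$. It equals $\Omega$ outside a compact subset of $Q$.

Two paths $g_z,g_z'$ with the same endpoint give forms related by the map $(w,z)\mapsto(g_z^{-1}g_z'(w),z)$, which is a deformation by Theorem \ref{thm:smale}. The choice of the path is therefore irrelevant for $\rhd$, and we write $\omega_g$ for any braid form of $g$. If $\omega_g$ is placed in the lower half of $Q$ and $\omega_k$ in the upper half, the result is a braid form of $gk$, because $g$ preserves $\Omega$.

The next lemma is the central step of the paper. We write $D_r=(-r,r)^2$.

\begin{lemma}\label{lem:reconnect}
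There are $0<\delta<R$ such that, for all $g,k\in\Ham_c(D_\delta)$,
\[
\omega_g\rhd\omega_{k^{-1}gk}\qquad\text{in }D_R\times(-R,R).
\]
\end{lemma}

\begin{proof}
We first bend the field lines into parabolas. On $\R^3$ put
\[
X_0=x-z^2,\qquad\omega^0=dX_0\wedge dy .
\]
In this proof only, we set $w=(X_0,y)$, and braid forms refer to the global coordinates $(w,z)$. Lemma \ref{lem:young} will be applied in the coordinates $(x,y,z)$. All the maps below are supported in one cube, independent of $g$ and $k$, and we take $R$ so large that this cube lies in $\{w\in D_R,\ |z|<R\}$.

Let
\[
N=\{w\in D_\delta,\ |z|<\delta\},
\]
where $\delta<1/4$ will be fixed in Step 2. Then $N\subset\{x<1/2\}$. We may take $\omega_g=\omega^0+\beta$, with $\beta$ compactly supported in $N$ and defined by a path $g_z$ in $\Ham_c(D_\delta)$.

\emph{Step 1: detaching a ring.} Choose $\sigma\in C_c^\infty(1,3)$ with
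\[
\sigma(x)^2<2x\ \text{ for }0<x<2,\qquad\sigma(2)=2,\qquad\sigma'(2)=1 .
\]
Choose $\kappa=\kappa(y,z)\in C_c^\infty(\R^2)$ equal to one on $[-2,2]^2$, with $\norm\sigma_{L^\infty}\norm{\partial_z\kappa}_{L^\infty}<1$. The diffeomorphisms
\[
\psi_{\theta,t}(x,y,z)=\big(x,\,y,\,z+t\sigma(x)\kappa(y,z)\sin\theta\big)
\]
are supported in $\{x>1\}$, where $\beta=0$. Lemma \ref{lem:young} gives
\[
\omega^0+\beta\rhd\omega^1+\beta,\qquad\omega^1=dX_1\wedge dy,\qquad X_1=x-z^2-\tfrac12\sigma^2\kappa^2 .
\]
The function $q(x)=x-\sigma(x)^2/2$ is positive on $(0,2)$ and has simple zeros at $0$ and $2$. Hence
\[
\Gamma=\{y=0,\ 0\leq x\leq2,\ z^2=q(x)\}
\]
is a smooth circle through the origin. Near $\Gamma$ we have $X_1=q(x)-z^2$. So, in a neighbourhood of $\Gamma$, the map $\pi=(X_1,y)$ is a submersion whose zero set is $\Gamma$.

\emph{Step 2: rearranging the ring.} Take a compact neighbourhood $U$ of $\Gamma$ with these two properties. For $\delta_0$ small, $\pi(\partial U)$ misses $D_{\delta_0}$. Then $T=U\cap\pi^{-1}(D_{\delta_0})$ is an open neighbourhood of $\Gamma$, and $\pi:T\to D_{\delta_0}$ is a proper submersion. Fix $\delta<\min(\delta_0,1/4)$ so small that $\overline N\subset T$.

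Near $\overline N$ we have $\pi=w$. By a partition of unity, there is a plane field on $T$ which is transverse to the fibres of $\pi$ and equals $\ker dz$ on $N$. Lift to this plane field a time-dependent Hamiltonian field, supported in $D_\delta$, which generates $k$. The lift has compact support in $T$, so its time-one map $\Phi$ is a deformation. It satisfies
\[
\pi\circ\Phi=k\circ\pi\ \text{ on }T,\qquad\Phi(w,z)=(k(w),z)\ \text{ on }N .
\]
The form $\omega^1$ is the pullback by $\pi$ of the area form, so the first identity gives $\Phi^*\omega^1=\omega^1$. By the second, $\beta'=\Phi^*\beta$ is supported in $N$, and $\omega^0+\beta'$ is the braid form of the path $k^{-1}g_zk$. Thus
\[
\omega^1+\beta\rhd\omega^1+\beta' .
\]

\emph{Step 3: reattaching the ring.} It remains to show that $\omega^1+\beta'\rhd\omega^0+\beta'$. We do this by an average, supported in $\{x>1/2\}$, which makes $X_1$ increasing in $x$ again.

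Note that $\partial_xX_1=1$ outside $[1,3]\times\supp\kappa$. Let $L=\norm{\partial_xX_1}_{L^\infty}$, and choose $\tau\in(0,1)$ with $24\tau L<1-\tau$. Let $\xi$ be an increasing diffeomorphism of $\R$, supported in a compact subset of $(1/2,\infty)$, such that
\[
\xi\text{ maps }[2/3,3/4]\text{ affinely onto }[1,3],\qquad\xi'\geq2L/\tau\ \text{ on }[1,3].
\]
Let $\zeta\in C_c^\infty(\R^2;[0,1])$ equal one on $\supp\kappa$. For $r\in[0,1]$ consider the diffeomorphisms
\[
\Xi_r(x,y,z)=\big(x+r\zeta(y,z)(\xi(x)-x),\,y,\,z\big).
\]

We claim that $\widetilde X=(1-\tau)X_1+\tau X_1\circ\Xi_1$ satisfies $\partial_x\widetilde X>0$. If $(y,z)\notin\supp\kappa$, both terms have positive derivative in $x$. If $(y,z)\in\supp\kappa$, then
\[
\partial_x\widetilde X=(1-\tau)\,\partial_xX_1(x,y,z)+\tau\,\xi'(x)\,\partial_xX_1(\xi(x),y,z).
\]
For $x\in[2/3,3/4]$ this is at least $1-\tau-24\tau L>0$. For $x\in[1,3]$ we have $\xi(x)>3$, so it is at least $-L+2L>0$. For all other $x$ both terms are positive. This proves the claim. As $\partial_x\widetilde X=1$ outside a compact set, it has a positive lower bound.

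Now let $\ell:\R/2\pi\Z\to[0,1]$ be smooth and close in $L^1$ to the indicator function of an arc of length $2\pi\tau$. Then $X_2=\av{X_1\circ\Xi_{\ell(\theta)}}$ is close to $\widetilde X$ in $C^1$, so we may assume $\partial_xX_2>0$. Lemma \ref{lem:young}, applied to $\psi_{\theta,t}=\Xi_{t\ell(\theta)}$, gives
\[
\omega^1+\beta'\rhd dX_2\wedge dy+\beta' .
\]
Finally, $X_2=X_0$ outside a compact subset of $\{x>1/2\}$. Hence $\Theta(x,y,z)=(X_2+z^2,y,z)$ is a diffeomorphism supported in that set, and it is a deformation by linear interpolation. Since $X_0\circ\Theta=X_2$, pullback by $\Theta^{-1}$ turns the last form into $\omega^0+\beta'$.
\end{proof}

\begin{corollary}\label{cor:calabi}
In any box $D\times I$, we have $\Omega\rhd\omega_g$ for every $g\in\Ham_c(D)$ with $\Cal(g)=0$.
\end{corollary}

\begin{proof}
By an affine change of coordinates we may assume $D=D_R$. Let
\[
S=\{g\in\Ham_c(D):\ \Omega\rhd\omega_g\}.
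\]
This set does not depend on $I$, as one sees by rescaling $z$. Working in the two halves of the box in turn shows that $S$ is closed under products. Pulling back by $(w,z)\mapsto(k(w),z)$ shows that it is closed under conjugation by any $k\in\Ham_c(D)$.

Let $g,k\in\Ham_c(D_\delta)$. A deformation turns $\Omega=\omega_{\id}$ into the form equal to $\omega_{g^{-1}}$ in the lower half and to $\omega_g$ in the upper half. Applying Lemma \ref{lem:reconnect} in the upper half, we find $g^{-1}k^{-1}gk\in S$.

The inverse of a commutator is a commutator. Hence $S$ contains the normal subgroup of $\Ham_c(D)$ generated by the commutators of $\Ham_c(D_\delta)$. This subgroup lies in $\ker\Cal$, and it is nontrivial because $\Ham_c(D_\delta)$ is not abelian. By Theorem \ref{thm:banyaga} it equals $\ker\Cal$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:box}]
\emph{Step 1: reduction to a braid form.} For $t\in[0,1]$, the form $\Omega+t\,da$ restricts to an area form on each horizontal plane. So there are a horizontal field $v_t$ and a function $f_t$, both compactly supported, with
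\[
\iota_{v_t}(\Omega+t\,da)+a=f_t\,dz .
\]
The flow $\varphi_t$ of $v_t$ preserves $z$, and Cartan's formula gives
\[
\varphi_1^*(\Omega+da)=\Omega+dG\wedge dz,\qquad G=\int_0^1f_t\circ\varphi_t\,dt\in C_c^\infty(Q).
\]
Let $Y_z$ be the Hamiltonian field of $G(\cdot,z)$, and let $k_z$ be its flow with $z$ as time, starting from the identity at the lower end of $I$. The form $\Omega+dG\wedge dz$ and the braid form of the path $g_z=k_z^{-1}$ both have $\partial_z+Y_z$ in their kernel, and they agree on horizontal planes. They are therefore equal. The endpoint $g$ of the path has $\Cal(g)=-\int_QG$.

\emph{Step 2: the Calabi invariant.} For forms $A$ equal to $x\,dy$ outside a compact set, put $J(A)=\int_QA\wedge dA$. This number is unchanged by deformations, and by adding $df$ with $f\in C_c^\infty(Q)$. The forms $\varphi_1^*(x\,dy+a)$ and $x\,dy+G\,dz$ have the same differential, so they differ by such a $df$. Integrating by parts, we get
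\[
2\int_QG=J(x\,dy+G\,dz)=J(x\,dy+a)=\int_Q(2a\wedge\Omega+a\wedge da)=0 .
\]
By Corollary \ref{cor:calabi}, $\Omega\rhd\omega_g\rhd\Omega+da$.

\emph{Step 3: restoring the mass.} We now have $(\Omega,\mu)\chain(\Omega+da,\mu')$ for some $\mu'$ such that $\mu'-\mu$ is compactly supported with zero integral. By Step 1, $\Omega+da$ is the pullback of $\Omega$ by a diffeomorphism of $Q$, namely $\varphi_1^{-1}$ followed by $(w,z)\mapsto(g_z(w),z)$. So Lemma \ref{lem:mass} applies to it and gives $(\Omega+da,\mu')\chain(\Omega+da,\mu)$.
\end{proof}

\section{The Case of a Closed Manifold}\label{sec:global}

We pass from Proposition \ref{prop:box} to Theorem \ref{thm:main} in two stages. In Section \ref{sec:paths} we follow any path of constant helicity which stays away from the zeros and creates no new ones. In Section \ref{sec:limit} we show that the endpoints of such paths approximate every field of the level set.

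\subsection{Paths of Nonvanishing Fields}\label{sec:paths}

\begin{lemma}\label{lem:global}
Let $Q$ be a box in $M$, let $A$ be a $1$-form on $M$, and let $a$ be compactly supported in $Q$. If $(dA,\vol)\chain(dA+da,\vol)$ in $Q$, then $A\succ A+a$.
\end{lemma}

\begin{proof}
Let $(\omega_i,\mu_i)$, $0\leq i\leq m$, be the chain, extended by $(dA,\vol)$ outside $Q$. Since $H_c^2(Q)=0$, we can write $\omega_i=dA_i$ with $A_i-A$ compactly supported in $Q$, and with $A_0=A$, $A_m=A+a$. Set
\[
S_i=\cl\{u_{\varphi^*A}:\ \varphi\text{ isotopic to the identity},\ \varphi^*\vol=\mu_i\}.
\]
We show by induction that $u_{A_i}\in S_i$. This is clear for $i=0$. If $\varphi_n$ realize the step from $i$ to $i+1$, pullback by $\varphi_n$ maps $S_i$ into $S_{i+1}$, so $u_{\varphi_n^*A_i}\in S_{i+1}$. A closed $2$-form $\eta$ on $M$ can be written as $d\gamma$ on $Q$, and then
\[
\int_M(\varphi_n^*A_i-A_{i+1})\wedge\eta=\int_Q(\varphi_n^*\omega_i-\omega_{i+1})\wedge\gamma\to0 .
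\]
By \eqref{convforms}, $u_{A_{i+1}}\in S_{i+1}$. Since $S_m=\cl\Orb(u_A)$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:small}
Let $\omega$ be a closed $2$-form on $M$ with $\omega(p)\neq0$. There are an arbitrarily small connected open neighbourhood $V$ of $p$ and an $\eps>0$ with the following property. If $A'-A$ is compactly supported in $V$ and
\[
\Hel(A')=\Hel(A),\qquad\norm{dA-\omega}_{L^\infty}<\eps,\qquad\norm{dA'-\omega}_{L^\infty}<\eps,
\]
then $A\succ A'$.
\end{lemma}

\begin{proof}
Rescale flow box coordinates to obtain a chart $(-3,3)^3$ centred at $p$ in which $\omega$ is a positive multiple of $\Omega$. Let $V=(-1,1)^3$. For small $\eps$, on $[-5/2,5/2]^3$ both $dA$ and $dA'$ are positive on horizontal planes, and the kernel of $dA$ is spanned by $\partial_z+Y$ with $Y$ horizontal and $|Y|<1/8$.

The integral curves of this field through $D_2\times\{0\}$, followed for $|z|<2$, fill an open set $Q\supset V$. Use the initial point and the height $z$ as coordinates on $Q$. As $dA$ is closed, it becomes $b(w)\,\Omega$, with $b$ smooth and positive on $\overline{D_2}$. Put $m(y)=\int_{-2}^2b(x,y)\,dx$. The map
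\[
(x,y)\mapsto\Big(\frac1{m(y)}\int_{-2}^xb(x',y)\,dx',\ \int_{-2}^ym(y')\,dy'\Big)
\]
takes $D_2$ onto a rectangle and $b\,\Omega$ to $\Omega$.

Thus $Q$ is a box in which $dA=\Omega$ and $dA'\wedge dz>0$. For $a=A'-A$ we have $\int_Q(2a\wedge\Omega+a\wedge da)=\Hel(A')-\Hel(A)=0$. We conclude by Proposition \ref{prop:box} and Lemma \ref{lem:global}.
\end{proof}

\begin{proposition}\label{prop:path}
Let $U\subset M$ be open and connected, and let $(A_t)_{t\in[0,1]}$ be a path of $1$-forms, continuous in $C^\infty$. Assume that $\Hel(A_t)$ is constant, that $dA_t$ has no zeros in $U$, and that $A_t-A_0$ is supported in a fixed compact set $K\subset U$. Then $A_0\succ A_1$.
\end{proposition}

\begin{proof}
By compactness and transitivity, it suffices to fix $t_0$ and to prove that $A_s\succ A_t$ for all $s,t$ close to $t_0$.

We may assume that $K$ is connected. Cover it by sets $V_1,\dots,V_m\subset U$, given by Lemma \ref{lem:small} for $\omega=dA_{t_0}$ at points of $K$. Their union is connected, so we can number them in such a way that each $V_i$ with $i<m$ meets some $V_{j(i)}$ with $j(i)>i$. For $i<m$ let $c_i$ be a twist for $A_{t_0}$ supported in $V_i\cap V_{j(i)}$, and put $c_m=0$. Choose $\kappa_i\in C_c^\infty(V_i)$ with $\sum_i\kappa_i=1$ on $K$.

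Starting from $A^0=A_s$, define
\[
A^i=A^{i-1}+\kappa_i(A_t-A_s)-\sum_{l:\,j(l)=i}\lambda_lc_l+\lambda_ic_i,\qquad1\leq i\leq m,
\]
where $\lambda_m=0$ and, for $i<m$, the number $\lambda_i$ is chosen so that $\Hel(A^i)=\Hel(A_s)$. By \eqref{twist} this is a linear equation for $\lambda_i$. By induction on $i$, as $s,t\to t_0$ its coefficient tends to one, $\lambda_i\to0$, and $A^i\to A_{t_0}$ in $C^\infty$.

Each twist is added once and subtracted once, so $A^m=A_t$. Thus all the $A^i$ have the same helicity, and $A^i-A^{i-1}$ is compactly supported in $V_i$. For $s,t$ close to $t_0$, Lemma \ref{lem:small} gives $A^{i-1}\succ A^i$ for every $i$.
\end{proof}

\subsection{Passage to the Limit}\label{sec:limit}
A straight path between two forms may create zeros. The next lemma avoids them at the cost of a bounded oscillation. It is a special case of Gromov's convex integration \cite{Gr}. Since we need the uniform bound, we give a proof in Appendix \ref{app:corr}.

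\begin{lemma}\label{lem:corr}
Let $V$ be a chart in which $dA$ has no zeros, let $z$ be one of its coordinates, and let $e\in C_c^\infty(V)$. For all large $n$ there is a smooth path $(a_{t,n})_{t\in[0,1]}$ of $1$-forms, supported in a fixed compact subset of $V$, such that $a_{0,n}=0$ and $d(A+a_{t,n})$ has no zeros in $V$ for any $t$. Moreover
\[
a_{1,n}\to e\,dz\ \text{ uniformly},\qquad\sup_n\norm{da_{1,n}}_{L^\infty}<\infty .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Helicity is constant on orbits and continuous under bounded convergence, so $\cl\Orb(u)\subset\X_h$. For the converse, write $u=u_A$ and let $Z$ be the finite set of zeros of $dA$.

\emph{Step 1: a reservoir of helicity.} Let $c$ be a twist for $A$, supported in a closed ball $K_0$ of a flow box chart. Put $W=M\setminus(Z\cup K_0)$. For every $A'$ such that $A'-A$ is compactly supported in $W$, set
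\[
P(A')=A'+\big(h-\Hel(A')\big)c .
\]
By \eqref{twist}, $\Hel(P(A'))=h$.

Consider the paths $A_t$ starting at $A$, continuous in $C^\infty$, such that $A_t-A$ is supported in a fixed compact subset of $W$ and $dA_t$ has no zeros in $W$. Let $\mathcal A$ be the set of their endpoints. For such a path, $P(A_t)$ satisfies the hypotheses of Proposition \ref{prop:path} with the connected set $U=M\setminus Z$. Hence $A\succ P(A')$ for all $A'\in\mathcal A$.

\emph{Step 2: arbitrary changes in $W$.} We claim that, for every $1$-form $a$ compactly supported in $W$,
\begin{equation}\label{induct}
A\succ P(A'+a)\qquad\text{for all }A'\in\mathcal A .
\end{equation}
By Step 1 this holds for $a=0$. Every $a$ is a finite sum of forms $e\,dz$, each supported in a chart contained in $W$. So it suffices to pass from $a$ to $a+e\,dz$.

Let $A'\in\mathcal A$. Lemma \ref{lem:corr} gives $A_n'\in\mathcal A$ with $A_n'\to A'+e\,dz$ uniformly and with $dA_n'$ bounded. By \eqref{induct} for $a$, we have $A\succ P(A_n'+a)$. The numbers $\Hel(A_n'+a)$ converge to $\Hel(A'+e\,dz+a)$, so $P(A_n'+a)\to P(A'+e\,dz+a)$ in the sense of \eqref{convforms}. This proves the claim. In particular
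\begin{equation}\label{interior}
A\succ P(A+a)\qquad\text{for every $a$ compactly supported in }W.
\end{equation}

\emph{Step 3: shrinking the excluded set.} Let $A'$ be any form with $\Hel(A')=h$, and put $a=A'-A$. Fix $p_0\notin Z$. Around each $p\in Z\cup\{p_0\}$ take coordinates centred at $p$, using flow box coordinates for $dA$ at $p_0$. Let $\ell_p$ be the linear function with $d\ell_p=a$ at $p$. For small $r$, let $\kappa_{p,r}$ equal one on the ball of radius $r$ and vanish outside the ball of radius $2r$, with values in $[0,1]$ and $|d\kappa_{p,r}|\leq C/r$. Define
\[
b_r=\sum_p\kappa_{p,r}(a-d\ell_p),\qquad a_r=a-b_r-\sum_pd(\kappa_{p,r}\ell_p).
\]
Then $a_r$ vanishes on all the balls of radius $r$, and $A+a_r$ differs from $A'-b_r$ by an exact form. We have $|b_r|\leq Cr$ and $|db_r|\leq C$, and the support of $b_r$ has volume $O(r^3)$. Therefore
\[
\lambda_r:=h-\Hel(A+a_r)=2\int_Mb_r\wedge dA'-\int_Mb_r\wedge db_r=O(r^4).
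\]

At $p_0$ use the twist $c_r=r^{-3}f(\cdot/r)\,dz$, where $f$ is supported in the ball of radius $1/2$ and $2\int f=1$, and let $K_0$ be the closed ball of radius $r/2$. Then \eqref{interior} applies to $a_r$ and gives
\[
A\succ A'-b_r+\lambda_rc_r .
\]
Since $|\lambda_rc_r|\leq Cr$ and $|\lambda_r\,dc_r|\leq C$, the right-hand side converges to $A'$ in the sense of \eqref{convforms} as $r\to0$. Hence $A\succ A'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norms}]
(1) If $dA$ is transverse to the zero section, it has finitely many zeros, and this condition is open. To prove density, let $\Hel(A)=h$. We may assume that $dA\not\equiv0$: otherwise add to $A$ a small nonzero form $f\,dz$ supported in a chart, which does not change the helicity. Choose finitely many forms $a_i$ whose differentials span the $2$-forms at each point. By Sard's theorem, $d(A+\sum_i\eps_ia_i)$ is transverse to the zero section for arbitrarily small choices of $(\eps_i)$. By \eqref{twist}, a small multiple of a fixed twist for $A$ restores the helicity $h$, and it creates no zeros.

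(2) Let $\alpha,s<1$. The closure of $\Orb(u)$ in $\X$ for $C^\alpha$ or $H^s$ is closed under bounded convergence, so it contains $\X_h$ by Theorem \ref{thm:main}. If $s\geq1/2$ or $\alpha>1/2$, helicity is continuous and the closure equals $\X_h$.

For the remaining cases it suffices to show that $\X_h$ is dense in $\X$ for $C^\alpha$, $0<\alpha<1/2$. Fix a nonzero function $\kappa$ compactly supported in a chart, and let
\[
b_n=n^{-1/2}\kappa\,(\cos nz\,dx\pm\sin nz\,dy).
\]
Then $b_n\to0$ in $C^\alpha$ and $\Hel(b_n)=\mp\int\kappa^2\,dx\,dy\,dz$. For any $A'$,
\[
\Hel(A'+\lambda b_n)=\Hel(A')+2\lambda\int_Mb_n\wedge dA'+\lambda^2\,\Hel(b_n),
\]
and the integral in the middle tends to zero. With the right choice of sign there is thus a bounded sequence $\lambda_n$ such that $\Hel(A'+\lambda_nb_n)=h$. The claim follows, because $A\mapsto u_A$ is bounded in $C^\alpha$.

(3) This is proved in Appendix \ref{app:energy}.
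\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:taylor}]
We may assume $s\leq1/2$. Write $u_0=u_A$. By Theorem \ref{thm:norms} there is a volume-preserving $\varphi$, isotopic to the identity, such that $u_{\varphi^*A}$ is as close as we wish to $u_1$ in $H^{1-s}$. Take a divergence-free $v$ whose time-one map is $\varphi^{-1}$. Then $B(1)=\curl u_{\varphi^*A}$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:corr}}\label{app:corr}

\emph{Step 1: a family of loops.} Let $j_0$ be the first positive zero of the Bessel function $J_0$, so that $\av{e^{ij_0\sin\theta}}=0$. Choose smooth functions $\phi_1,\phi_2\geq0$ on $[0,\infty)$ with
\[
\phi_1(0)=0,\quad\phi_1=1\text{ on }[1,\infty),\qquad\phi_2=0\text{ on }[0,1],\quad\phi_2(r)=r\text{ for }r\geq2 .
\]
Define
\[
E_r(\theta)=\exp\big(j_0\phi_1(r)e^{i\theta}\big)+\phi_2(r)e^{ij_0\sin\theta}.
\]
Then $E_0=1$, and $\av{E_r}=1$ by the mean value property. For $r\leq1$ the loop is an exponential, while for $r\geq1$ it equals $(e^{j_0\cos\theta}+\phi_2(r))e^{ij_0\sin\theta}$. So $E_r$ never vanishes, and $|E_r|\geq r$ for $r\geq2$.

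\emph{Step 2: loops of nonzero $2$-forms.} Identify a form $\beta_1dx+\beta_2dy$ with the complex function $\beta_1+i\beta_2$, and write
\[
dA=b\,\Omega+\beta\wedge dz,\qquad d(e\,dz)=\gamma\wedge dz
\]
with $\beta,\gamma$ of this type. By assumption $\beta\neq0$ wherever $b=0$. Choose $R\geq2$ such that $R|\beta|>|\gamma|$ on the compact set $\{b=0\}\cap\supp e$, and choose $\kappa\in C_c^\infty(V;[0,1])$ equal to one on $\supp e$. Let $\lambda_1,\lambda_2$ be smooth and nondecreasing from $0$ to $1$ on $[0,1]$, with $\lambda_1=1$ on $[1/2,1]$ and $\lambda_2=0$ on $[0,1/2]$. Put
\[
F_t(p,\theta)=\beta(p)\,E_{\lambda_1(t)R\kappa(p)}(\theta)+\lambda_2(t)\gamma(p).
\]
Then $\av{F_t}=\beta+\lambda_2\gamma$. Moreover $F_t\neq0$ wherever $b=0$. This is clear if $\lambda_2\gamma=0$. Otherwise $\lambda_1\kappa=1$, and the first term has modulus at least $R|\beta|>|\gamma|$. By compactness, $|b|+|F_t|$ has a positive lower bound on $\supp\kappa$, uniformly in $t$ and $\theta$.

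\emph{Step 3: conclusion.} Define
\[
a_{t,n}(p)=\lambda_2(t)\,e(p)\,dz-\tfrac1nF_t^\sharp(p,nz).
\]
This form is supported in $\supp\kappa$ and vanishes at $t=0$, and $a_{1,n}\to e\,dz$ uniformly. Differentiating, we obtain
\[
d(A+a_{t,n})=b\,\Omega+F_t(p,nz)\wedge dz+O(1/n),
\]
uniformly in $t$ and on $\supp\kappa$. The right-hand side is bounded there, and by Step 2 it has no zeros for large $n$. \qed

\section{Some Remarks on the Energy Norm}\label{app:energy}

The oscillations used above disappear in the weak limit, but their energy does not. This cannot be avoided. The reason is the classical invariance of the helicity of an invariant subdomain \cite{Mof}.

\begin{proposition}\label{prop:energy}
For every $h\in\R$ and $\Lambda>0$ there is $u\in\F_h$ such that
\[
\norm{u'}_{L^2}\norm{\curl u'}_{L^2}\geq\Lambda\qquad\text{for all }u'\in\Orb(u).
\]
\end{proposition}

\begin{proof}
Embed a closed solid torus $T=\overline D\times\R/\Z$ in $M$, with coordinates $(w,z)$. Choose $A_0$ equal to $x\,dy$ near $T$. By Sard's theorem, after a perturbation supported outside $T$, we may assume that $dA_0$ has finitely many zeros.

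Take $G_1,G_2\in C_c^\infty(D)$ with disjoint supports and with
\[
2\int_DG_1=\Lambda,\qquad2\int_DG_2=h-\Hel(A_0)-\Lambda .
\]
Put $G=G_1+G_2$ and $A=A_0+G\,dz$. In $T$ we have
\[
dA=\Omega+dG\wedge dz\neq0,\qquad A\wedge dA=(G-x\,\partial_xG)\,dx\wedge dy\wedge dz .
\]
Hence $u=u_A\in\F_h$.

Let $f\in C_c^\infty(D;[0,1])$ equal one near $\supp G_1$ and zero near $\supp G_2$, and regard it as a function on $M$. Then $f\,dA$ is closed and $\int_Mf\,A\wedge dA=\Lambda$. Let $u'=u_{\varphi^*A}\in\Orb(u)$. Since $\varphi^*(f\,dA)$ is closed, its integral against $\varphi^*A$ does not change when an exact form is added to $\varphi^*A$. Therefore
\[
\int_M(f\circ\varphi)\,u'\cdot\curl u'\ \vol=\int_M\varphi^*(f\,A\wedge dA)=\Lambda ,
\]
and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

To obtain item (3) of Theorem \ref{thm:norms}, fix $u_1\in\X_h$ and take $\Lambda>\norm{u_1}_{L^2}\norm{\curl u_1}_{L^2}$. Then $u_1$ is not in the $H^1$ closure of $\Orb(u)$.

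\begin{remark}
For $h=0$, the field of Proposition \ref{prop:energy} has $0\in\cl\Orb(u)$ by Theorem \ref{thm:main}, although no sequence in $\Orb(u)$ converges boundedly to $0$. So the iterated limits allowed by Definition \ref{def:conv} are necessary. A single Young measure still remembers the helicity of subdomains, and this information is lost only when the measure is replaced by its barycentre before the next oscillation is introduced.
\end{remark}

\end{document}
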